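# Generic two-parameter families of vector fields on the sphere are structurally stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arnold conjectured that generic finite-parameter families of vector fields on $S^2$ are structurally stable with respect to weak topological equivalence. This is known for one parameter, and there are counterexamples with three. We prove the conjecture for two parameters. The result is global in the parameter as well as in the phase space: over any compact surface, an explicit open dense set of families is stable.

## 1. Introduction

Let $B$ be a compact smooth surface, possibly with boundary. We consider $C^\infty$ families $V=\{v_\varepsilon\}_{\varepsilon\in B}$ of vector fields on $S^2$, with the $C^\infty$ topology.

Families $V$ and $W$ are *weakly equivalent* if there are a homeomorphism $h:B\to B$ and orientation-preserving homeomorphisms $H_\varepsilon:S^2\to S^2$ taking oriented orbits of $v_\varepsilon$ to those of $w_{h(\varepsilon)}$. The equivalence has *Sep-tracing* [GKS] if it takes continuous families of hyperbolic saddles, and of their local separatrices, to continuous families.

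The following is known about Arnold's conjecture [AAIS].

* Generic one-parameter local families are stable. Following Sotomayor [So] and Malta–Palis [MP], this was proved in [IS], [St] and [GIS].
* There are open sets of unstable three-parameter families. This was shown in [IKS] for moderate equivalence, and in [GKS] for weak equivalence with Sep-tracing.
* For two parameters, stability is known for particular classes of local families: a saddle-node with a parabolic cycle [Il], and a homoclinic saddle-node with a parabolic cycle [Do]. The polycycles of codimension two are listed in [KS]. Bifurcations near individual polycycles have been studied by many authors; see [Du] and the references in [GKS]. A product theorem for non-interacting degeneracies is proved in [BI].

The general two-parameter case is the first problem posed in [GIS]. It is called "wide open" in [GKS] and is still listed as open in [Do]. We solve it. *Good* families are defined by explicit conditions in Section 3.

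**Theorem.** *Good families form an open dense set in the space of families with base $B$. If $V$ is good and $\eta>0$, then every family sufficiently close to $V$ is weakly equivalent to $V$, with Sep-tracing, through a homeomorphism $h$ that is $\eta$-close to the identity.*

In particular, the germ of a good family at any parameter value is equivalent to the germ of any nearby family at a nearby value. Since the space of families is separable, good families fall into countably many classes, so they have no moduli. Together with [GKS], this shows that three is the least number of parameters for which instability is locally generic. We make no claim about the finer moderate equivalence.

The bifurcation diagram usually has infinitely many curves and crossing points, and we do not bring it to a normal form. We prove that all points near a good point are good, and we determine which curves can approach a point of codimension two (Sections 4 and 5). This suffices to move the diagram by an isotopy when the family is deformed. A theorem of Oversteegen and Tymchatyn extends the isotopy to the base (Section 6).

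## 2. Local tools

In this section $\mu$ is a parameter of any finite dimension. For normalizing coordinates, "smooth" means $C^r$ with a fixed large $r$. We write $d$ for the total differential in $\mu$, and $\partial_\mu$ for the differential at a fixed phase point. Coordinates on transversals increase to the left of the flow, so transition maps are increasing.

**Saddles.** The characteristic number $\lambda$ of a hyperbolic saddle is the modulus of the ratio of its negative eigenvalue to its positive one. In terms of distances to the separatrices, the passage near the saddle is
$$D(x)=c(\mu)x^{\lambda(\mu)}(1+\rho),\qquad c>0,$$
where $\rho$ and its derivatives under $x\partial_x$ and $\partial_\mu$ are $O(x^\kappa)$ for some $\kappa>0$ [MV]. Hence
$$\frac{xD'}{D}=\lambda+O(x^\kappa),\qquad \frac{xD''}{D'}=\lambda-1+O(x^\kappa),\qquad \partial_\mu D=O(D|\log x|).\tag{1}$$

**Semi-hyperbolic points.** Up to time reversal, an unfolding of such a point has the smooth orbital normal form $\dot x=a(x,\mu)$, $\dot y=-y$ [IY1]. For a saddle-node it is
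$$\dot x=(x^2+\varepsilon)\,g(x,\mu),\qquad \dot y=-y,\qquad g>0,\quad \varepsilon=\varepsilon(\mu).\tag{2}$$
We call the saddle-node (2) *attracting*. It has one central unstable separatrix, two strong stable separatrices, and a nodal sector.

Fix a small $\delta$. Let $\tau$ be the time of travel from $x\ge-\delta$ to $\delta$, and let $m$ be the minimum of $x^2+\varepsilon$ on the way. The time derivative of $\log(x^2+\varepsilon)$ is $2xg$, so $1/m=O(e^{\tau/2})$. The first derivatives of $\tau$ in $(x,\mu)$ are $O((1+\tau)/m)$. Therefore
$$e^{-\tau}\ \text{and its first derivatives in }(x,\mu)\text{ tend to }0\text{ as }\tau\to\infty.\tag{3}$$
In particular, for $\varepsilon>0$ the passage from $x=-\delta$ to $x=\delta$ is $y\mapsto k(\mu)y$, where $k,dk\to0$ as $\varepsilon\to0$.

**Double cycles.** A *polycycle* is a closed chain of singular points and orbits. It is *monodromic* if it has a return map on one side. A *gate* of a double (parabolic) cycle, or of a monodromic polycycle, is a nearby closed transversal all of whose orbits spiral to it. It is an *entrance* gate if they do so in forward time, and an *exit* gate otherwise.

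The return map of a double cycle is the time-one map of a unique smooth vector field (Takens). The time of this field gives *canonical coordinates* in $\mathbb R/\mathbb Z$ on both gates, unique up to rotation [GIS]. The next lemma is a form of the embedding theorem of [IY2]; see also [GIS, Il]. We include a proof because we need several parameters.

**Lemma 1.** *Let $v_0$ have a double cycle. There is a smooth function $\varepsilon(\mu)$ such that the cycle persists for $\varepsilon=0$, splits into two hyperbolic cycles for one sign of $\varepsilon$, and disappears for the other sign (the open side). On the closure of the open side the gates have coordinates, smooth jointly with $\mu$ and canonical for $\varepsilon=0$, in which the passage from entrance to exit is the rotation by*
$$\theta(\varepsilon)=-\pi\,\operatorname{sgn}\varepsilon/\sqrt{|\varepsilon|}.$$

*Proof.* By the preparation theorem, the return map can be written $x+qg$ with $q=x^2+\varepsilon$ and $g>0$. For every $n$ there is a smooth field $u$, a positive multiple of $q$, whose time-one map equals the return map modulo $q^n$. For $n=2$ take $u=q\log(1+2xg)/(2x)$. For the induction step, adding $q^n\zeta$ to $u$ changes its time-one map by $q^n\zeta J$ modulo $q^{n+1}$, where $J(0,0)=1$.

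For $\varepsilon\ge0$ the orbits on an annulus $|x|\le\delta$, $s\in\mathbb R/\mathbb Z$, are therefore given in suitable coordinates by
$$ds/dx=1/u+q^{n-2}b(x,s,\mu)$$
with $b$ smooth. On the half $\pm x\ge0$ put $T_\pm=\int_{\pm\delta}^x d\xi/u$ and $\varphi=s-T_\pm$. Then
$$d\varphi/dx=q^{n-2}b(x,\varphi+T_\pm,\mu).$$
Derivatives of $T_\pm$ of order $j$ are $O(q^{-j-1})$. So for large $n$ the right side extends as a $C^r$ function to $q=0$.

Label the orbits in each half by the value of $\varphi$ at $x=0$. These labels are smooth up to $\varepsilon=0$. They are canonical there, since $T_\pm$ differs from the Takens time by a constant plus $o(1)$ as $x\to0$.

For $\varepsilon>0$ the two labels of an orbit differ by $\int_{-\delta}^{\delta}d\xi/u$. Dividing $1/g$ by $q$ with remainder shows that this equals $\pi\alpha(\mu)/\sqrt\varepsilon+\beta(\mu)$, with $\alpha>0$ and $\beta$ smooth. Absorb $\beta$ in one label and $\alpha$ in $\varepsilon$, and adjust the signs. ∎

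## 3. Good families

A *separatrix* is an orbit bounding a hyperbolic sector, or a half of the strong manifold of a semi-hyperbolic point. A *connection* is an orbit that is both an unstable and a stable separatrix. A *loop* is a connection from a hyperbolic saddle to itself. It is attracting if $\lambda>1$, repelling if $\lambda<1$, and *neutral* if $\lambda=1$.

For a double cycle, let $a_i$ be the canonical coordinates of the unstable separatrices on its entrance gate. Let $b_j$ be those of the stable separatrices on its exit gate. A *synchronization* is an unordered pair $(i,j)\ne(i',j')$ with $a_i-b_j=a_{i'}-b_{j'}$.

We assign weights to degeneracies as follows.

* Weight 1: a weak focus of order one; a saddle-node; a double cycle; a connection; the neutrality of a loop; a synchronization.
* Weight 2: a weak focus of order two; a semi-hyperbolic point of multiplicity three; a nondegenerate Bogdanov–Takens point; a cycle of multiplicity three.
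* Weight 3: any other nonhyperbolic singular point or cycle.

The weight of a field is the sum of the weights of its degeneracies. Thus a neutral loop contributes 2 in total. Fields of weight 0 are the Morse–Smale fields; they form an open set and are structurally stable.

Let $K$ be a double cycle or an attracting loop, with entrance gate $C$. Let $K'$ be another double cycle or a repelling loop, with exit gate $C'$. We say that $K'$ *faces* $K$ if the annulus between $C'$ and $C$ contains neither $K$ nor $K'$. In this situation we use the following notation.

* $c_k\in C'$ and $d_l\in C$ are the points of the stable and unstable separatrices, respectively, of the saddles in the annulus.
* $f$ is the transition map from $C'$ to $C$. Its domain is a union of components of $C'\setminus\{c_k\}$.
* The numbers $a_i$ are those of $K'$, and the numbers $b_j$ are those of $K$. For a loop we take the single number $0$.
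* For $x\in\mathbb R/\mathbb Z$, the set $U(x)\subset C$ consists of the points $d_l$ and of those points $f(a_i+x)$ that are defined.

A field is *admissible* if it has weight at most 1, or has weight 2 and satisfies two conditions.

**(G1)** Every hyperbolic saddle has $\lambda\ne1$, except the saddle of a neutral loop. The return map $cx+o(x)$ of a neutral loop has $c\ne1$. A polycycle formed by two connections between two hyperbolic saddles has $\lambda_1\lambda_2\ne1$.

**(G2)** Suppose $K'$ faces a double cycle $K$. For each $x$, at most one of the equations
$$u-u'=b_j-b_{j'},\qquad u,u'\in U(x),\quad j<j',$$
holds. If one holds, then $u-u'$ has nonzero derivative in $x$, and no equality $a_i+x=c_k$ holds. The same is required after time reversal.

A degeneracy of weight $k\le2$ persists under perturbation exactly when $k$ *defining functions* vanish. For singular points and cycles these are the usual unfolding parameters. For a connection we take the coordinate of the unstable separatrix minus that of the stable one on a section. For neutrality we take $\lambda-1$, and for a synchronization $a_i-b_j-a_{i'}+b_{j'}$. A function that makes sense only while a nonhyperbolic point or cycle persists is extended smoothly off that locus.

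**Definition.** A parameter value $\varepsilon$ is *good* if $v_\varepsilon$ is admissible and its defining functions have independent differentials along $B$. If $\varepsilon\in\partial B$, we require independence along $\partial B$. A family is *good* if all parameter values are good.

**Proposition 2.** *Good families are dense.*

*Proof.* By multijet transversality, in a residual set of families the singular points of each field have total weight at most 2. If such a field is not admissible, it has one of the following.

1. A cycle of multiplicity at least four.
2. A collection of degeneracies of total weight 3 or 4. We form it by starting with all nonhyperbolic singular points and adding degeneracies one at a time until the weight exceeds 2. A synchronization is added after its cycle, and neutrality after its loop. The collection has at most two synchronizations.
3. Degeneracies of weight 2, and an equality violating (G1) or (G2).

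Each is locally described by a system of equations in which the number of equations exceeds the number of auxiliary unknowns by at least three. There is one auxiliary unknown $x$ in case 1 and for (G2), and none otherwise. Collections of weight at most 2 are described by their defining functions.

All these equations are smooth in finite-dimensional families. Indeed, separatrices vary smoothly while their singular point persists, by the normal forms above or, for a cusp, by blowing up. Canonical coordinates vary smoothly by Lemma 1.

Each system is a submersion on a suitable finite-dimensional space of perturbations. To see this, order its equations in four groups.

* Conditions on jets at singular points. These jets can be changed independently.
* Conditions on return maps of cycles. Their jets can be changed arbitrarily in flow boxes on the cycles.
* Splittings of connections, and the multiplier $c$. These can be changed independently in disjoint flow boxes on the connections.
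* Synchronizations and the equations in (G2). Flow boxes on the distinct orbits involved change the points $a_i,b_j,c_k,d_l$, and the 1-jets of $f$ at the relevant points, independently. Two different synchronization equations are non-proportional linear forms in the points. An equation in (G2) involves a value of $f$, since otherwise the field would have a synchronization and weight at least 3. So its derivative in $x$ can be changed too.

The perturbations used for one group do not affect the earlier groups. Hence the differential is block triangular and onto.

Countably many such local systems suffice. Each is specified by finitely many sections and neighbourhoods, which can be taken from a countable list, and by integer bounds on transition times. Cover the domain of each system by countably many closed sets on which one fixed space of perturbations works. Transversality of a family to the system over one of these sets is an open condition, and it is dense by Sard's theorem. The same holds for the restriction to $\partial B$. Baire's theorem finishes the proof. ∎

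## 4. The diagram near a good point

We now add a parameter $t$ and consider a smooth family $v_{\varepsilon,t}$, extended slightly beyond the boundary of its base. A point $(\varepsilon,t)$ is good if it is good in its slice $t=\mathrm{const}$. Let $\Sigma$ be the closed set of points of positive weight, and $Z$ the set of points of weight 2, called *vertices*. Their slices are $\Sigma_t$ and $Z_t$.

Near a good point $O$ we use coordinates $\mu=(\varepsilon_1,\varepsilon_2,t)$ centred at $O$. If $O$ has weight 1, its defining function is $\varepsilon_1$. If $O$ is a vertex, its defining functions are $\varepsilon_1,\varepsilon_2$, and we call the line $\varepsilon_1=\varepsilon_2=0$ the *axis*.

A *wall* is a connected smooth surface along which a weak focus, saddle-node, double cycle or connection persists. A set is *remote* if its closure misses the axis. A *ray* is a part of a wall, disjoint from the axis, parametrized by a smooth embedding $\psi:(0,1]\times J\to\Sigma$ such that $\psi(s,t)\in\Sigma_t$ and $\psi(s,t)\to(0,0,t)$ uniformly as $s\to0$. Here $J$ is the $t$-interval of the chart.

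**Proposition 3.** *A good point $O$ has a neighbourhood $N$ consisting of good points.*

*If $O$ has weight 1, then $\Sigma\cap N$ consists of the wall $\varepsilon_1=0$ and possibly a sequence of disjoint walls. These are graphs over $(\varepsilon_2,t)$ converging to $\varepsilon_1=0$ in $C^1$. All their points have weight 1.*

*If $O$ is a vertex, then:*

**(a)** *there is a constant vector $e$ such that every point of $\Sigma_t\cap N$ either lies on an arc of $\Sigma_t$ ending at the axis, or is an interior point of a $C^1$ arc of $\Sigma_t$ transverse to $e$;*

**(b)** *no path of vertices off the axis, along which the degeneracies persist, tends to the axis;*

**(c)** *there are countably many rays such that every path in $\Sigma\setminus Z$ tending to the axis eventually lies in one of them.*

The proof occupies this section and the next. The symbol $o(1)$ denotes a quantity that is as small as we please if the sections are short and then $N$ is small. All estimates are uniform in the number of turns an orbit makes.

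### 4.1. Where new degeneracies can occur

An unstable separatrix of $v_0$ is *idle* if it has a section that meets no stable separatrix of $v_\mu$ for small $\mu$. A separatrix entering the interior of the nodal sector of an attracting saddle-node *feeds* the central separatrix of that point.

**Lemma 4.** *Let $v_0$ be admissible.*

1. *An unstable separatrix is idle unless it, or a separatrix that it feeds in one or more steps, is a connection or crosses a gate.*
2. *Apart from the small loop near a Bogdanov–Takens point, every connection of $v_\mu$ starts along a non-idle separatrix of $v_0$.*
3. *Nonhyperbolic cycles of $v_\mu$ lie near a nonhyperbolic singular point, a nonhyperbolic cycle, or a polycycle containing a connection.*

*Proof.* Consider an unstable separatrix that is not a connection and crosses no gate. By the Poincaré–Bendixson theorem, it tends to an attracting point or cycle, or it feeds a central separatrix.

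In the first case it is idle. Indeed, a small trapping neighbourhood of the attractor can contain stable separatrices of $v_\mu$ only for a triple node, and these lie near the strong manifold.

In the second case, by (2), nearby orbits end at a node, end inside the nodal sector, or emerge near the central separatrix. If central separatrices feed each other cyclically, nearby orbits are trapped and never end along a separatrix. This proves 1.

By the local normal forms, an unstable separatrix of $v_\mu$ either stays near a singular point of $v_0$ or leaves along an unstable separatrix of $v_0$. The only connection of the first kind is the Bogdanov–Takens loop. This proves 2.

A Hausdorff limit of cycles is a singular point, a cycle or a polycycle [Ro, Ch. 2]. Up to time reversal, a polycycle without connections consists of central separatrices feeding each other. Cycles near it are hyperbolic by (3). This proves 3. ∎

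Below, an orbit *escapes* if it runs along an idle separatrix. Such an orbit is not a connection. We also use the classical fact that cycles born from a weak focus of order one or from a non-neutral loop are hyperbolic.

### 4.2. Gates and points of weight one

**Lemma 5.** *Let $K$ be a double cycle or an attracting loop, with defining function $\varepsilon$ and entrance gate $C$. Suppose that the disc bounded by $C$ and containing $K$ has no other nonhyperbolic point, nonhyperbolic cycle or connection. Then stable separatrices of $v_\mu$ meet $C$ only for one sign of $\varepsilon$ (the open side). They meet it at points $b_j(\mu)+y(\mu)$, where the $b_j$ are smooth and distinct. As $\varepsilon\to0$,*
$$|y|\to\infty,\qquad dy=-A\,(d\varepsilon+o(1)),\qquad A\to+\infty.\tag{4}$$
*For a loop there is just one such point.*

*Proof.* For a cycle take $y=-\theta(\varepsilon)$ in Lemma 1.

For a loop we may assume, after a reflection, that the return map is $R(x)=\varepsilon+D(x)$ for $x>0$. The stable separatrix is at $x=0$, and orbits with $x<0$ escape. The open side is $\varepsilon<0$. By (1), $R'=o(1)$ and $\partial_\mu R=d\varepsilon+o(1)$. So the successive intersections $x_m$ of an orbit with the section have uniformly bounded differentials.

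The stable separatrix meets $C$ at the point $y$ determined by $x_n(y,\mu)=0$, where $n\to\infty$ as $\varepsilon\to0$. Since $D(x_{n-1})=|\varepsilon|$, we have $x_{n-1}\to0$, and hence $\partial_\mu x_n=d\varepsilon+o(1)$. Also $0<\partial_yx_n=O(2^{-n})$. This gives the formula for $dy$. Each additional turn changes the lift of $y$ by one, so $|y|\to\infty$. ∎

*Proof of Proposition 3 for weight 1.* Suppose that $v_0$ has no gate. Then the only possible non-idle separatrix is a connection, and it escapes once it is broken. So $\varepsilon_1=0$ is the only wall.

Otherwise Lemma 5 applies, possibly after time reversal. The unstable separatrices meet $C$ at smooth points $a_i(\mu)$, and new connections are given by
$$a_i(\mu)-b_j(\mu)-y(\mu)\in\mathbb Z.\tag{5}$$
Two such equations cannot hold at once, since there is no synchronization. By (4), they define graphs converging to $\varepsilon_1=0$ in $C^1$, and their points are good. ∎

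The same proof applies to a disc that is bounded by a closed transversal and contains one degeneracy of weight 1.

### 4.3. Two elementary lemmas

**Lemma 6.** *Let $R$ be an increasing map of an interval, depending on $\mu$.*

1. *If $R''<0$ wherever $R'=1$, then a nonhyperbolic fixed point is double, and $R(x)<x$ at all other points.*
2. *If $\partial_\mu R=d\varepsilon+o(1)$ and $dx$ is a nonnegative multiple of $d\varepsilon+o(1)$, then $d(R^n(x))=A_n(d\varepsilon+o(1))$ with $A_n\ge1$, for all $n\ge1$.*

*Proof.* In 1, the function $R'-1$ has at most one zero, and it changes sign there from $+$ to $-$. In 2, use $d(R(x))=R'dx+\partial_\mu R$ and the convexity of a narrow cone around $d\varepsilon$. ∎

Part 2 applies to a separatrix arriving from a gate, provided $R'\le\mathrm{const}<1$ at $\mu=0$. Indeed, at $\mu=0$ the differentials of its late intersections with the section tend to a positive multiple of $d\varepsilon$.

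For fixed $n$, the $n$th intersection of such a separatrix with a section does not lie on a stable separatrix at $\mu=0$. So *the walls on which it makes a connection with a saddle of the polycycle are remote*.

**Lemma 7.** *Let $(u,w,t)$ be coordinates in which the axis is $u=w=0$. Let $E$ be a union of walls that is closed in $\{w>0\}$ and consists of good points of weight 1. Suppose these walls are transverse to $\partial_u$, and $u\to0$ on $E$ as $w\to0$. Then near the axis $E$ is a countable union of rays.*

*Proof.* The projection of $E$ to a small rectangle $\{0<w<\delta\}\times J$ is proper. Near each point of $E$, the weight 1 case shows that $E$ is a countable union of graphs over one open subset of the rectangle. So each path component of $E$ is a covering of the rectangle, and hence a graph over it. ∎

## 5. Proof of Proposition 3 at a vertex

In each case we find all degeneracies near $O$ and check their independence. For (b) and (c) we show that every wall is remote or is, near the axis, a union of rays, and that vertices off the axis lie on remote sets. For (a) we give a vector $e$, in the coordinates $(\varepsilon_1,\varepsilon_2)$, transverse to the remote walls.

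Admissibility of the other vertices will be automatic. Whenever they occur, all nearby saddles have $\lambda\ne1$; a saddle born from a saddle-node has $\lambda$ near $0$ or $\infty$. Each such vertex is a synchronized cycle or has a connection crossing a closed transversal. Such a connection lies on no polycycle. So (G2) and the rest of (G1) are vacuous there.

### 5.1. A singular point or cycle of weight two

All unstable separatrices are idle, so only the local bifurcation occurs. The local diagrams are classical, and they persist with an extra parameter [CLW, Ku].

* A triple point has two rays of saddle-nodes.
* A triple cycle has two rays of double cycles.
* A weak focus of order two has two rays of weak foci and one ray of double cycles.
* A Bogdanov–Takens point has two rays of saddle-nodes, one of weak foci, and one of non-neutral loops.

The rays are disjoint and their degeneracies are unfolded transversally. The double cycles have no synchronization: up to time reversal, they lie in a trapping region without saddles.

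### 5.2. A synchronized double cycle

Let $\varepsilon_1$ define the cycle and $\varepsilon_2$ the synchronization. The walls other than $\varepsilon_1=0$ are given by (5). They are remote, with conormals $d\varepsilon_1+o(1)$. Two of these equations can hold together only for the synchronized pair. Their difference is then $\varepsilon_2$, so they are independent. Take $e=(1,0)$.

### 5.3. A neutral loop

Reverse time so that $c<1$, and put $\varepsilon_2=\lambda-1$. The return map is $R(x)=\varepsilon_1+D(x)$, and $R'=(c+o(1))x^{\varepsilon_2}$. Where $R'=1$ we have $\varepsilon_2<0$ and $|\varepsilon_2|\asymp1/|\log x|$. By (1), at such points
$$xR''/R'=\varepsilon_2+O(x^\kappa)<0.$$
So Lemma 6 applies.

Every connection ends at $x=0$, so there is at most one. It is either the loop, on $\varepsilon_1=0$, or comes from the gate. The latter walls are remote, with conormals $d\varepsilon_1+o(1)$.

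If there is a double cycle, then $R(0)<0$ and the separatrices from the gate converge to the cycle. So there is no connection. Only one stable separatrix comes from the cycle, so there is no synchronization. The defining function of the cycle has differential proportional to $\partial_\mu R=d\varepsilon_1+o(1)$. On the set of double cycles, $x\to0$ and hence $\varepsilon_1\to0$ as $\varepsilon_2\to0$. By Lemma 7 this set consists of rays. Take $e=(1,0)$.

In all remaining cases $v_0$ has two degeneracies $K_1,K_2$, each a weak focus, saddle-node, double cycle or connection.

### 5.4. One degeneracy lies behind a gate of the other

Suppose that one degeneracy is a double cycle, or is a loop with the other degeneracy on its monodromic side. After renumbering and time reversal, $K_2$ is a double cycle or an attracting loop, and its entrance gate $C$ separates it from $K_1$.

There are three kinds of walls:

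* the wall $\varepsilon_2=0$;
* the *upstream* walls, obtained by applying §4.2 to the disc containing $K_1$;
* the *mixed* walls, of connections crossing $C$.

Upstream walls have conormals $d\varepsilon_1+o(1)$, and all but $\varepsilon_1=0$ are remote. By Lemma 5, a mixed wall has an equation
$$F=u-b_j-y\in\mathbb Z,$$
where $u(\mu)$ is a *trace*, that is, a point where an unstable separatrix meets $C$.

**Traces.** If $K_1$ faces $K_2$, apply Lemma 5 in reversed time. For $\varepsilon_1$ on its open side, unstable separatrices cross the exit gate $C'$ at points $a_i(\mu)+x(\mu)$, where
$$|x|\to\infty,\qquad dx=A_1(d\varepsilon_1+o(1)),\qquad A_1\to+\infty.$$

In all cases, following the separatrices to $C$ gives this list of traces.

1. A continuation of a separatrix of a hyperbolic saddle or of a central separatrix. Here $du=O(1)$.
2. A separatrix that has passed through a vanished attracting saddle-node, or has come from the gate of a broken attracting loop. Here $du=O(1)$, by (3) or by the proof of Lemma 5.
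3. A broken connection that has passed the saddle at its end. Here $u=u_0(\mu)+\operatorname{sgn}(\varepsilon_1)D(|\varepsilon_1|)$.
4. In the facing case, $u=f(a_i+x;\mu)$. The map $f(z;\mu)$ is smooth, except that near an end $c_k$ of its domain it has the form $d_l\pm D(|z-c_k|)$.
5. A strong separatrix of a repelling saddle-node, or of the saddle born from it. Here $u$ is a smooth function of $\sqrt{-\varepsilon_1}$ and $\mu$.

By (1), in cases 1–4
$$du=A(d\varepsilon_1+o(1))+O(1),\qquad A\ge0.$$
In case 5, $du=A\,d\varepsilon_1+O(1)$ with $A$ of either sign.

Moreover, $du=O(1)$ *along every upstream wall*. Only case 4 needs comment. On a wall $a_{i'}+x=c_k$ we have $dx=O(1)$. The other points $a_i+x$ stay away from all the $c_k$, because $v_0$ has no synchronization.

By (4), $dF=du+A_2(d\varepsilon_2+o(1))+O(1)$ with $A_2\to+\infty$. So in each slice the mixed walls are transverse to the upstream walls. They are also transverse to $e=(1,1)$, or to $e=(0,1)$ if $K_1$ is a saddle-node. In the latter case $\varepsilon_1=0$ is the only upstream wall. This gives (a).

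**Coincidences.** If $K_2$ is a loop, there is at most one mixed connection. Let $K_2$ be a double cycle. Then two mixed connections, or a synchronization of $K_2$, require
$$G=u-u'-b_j+b_{j'}\in\mathbb Z,\qquad j<j'.\tag{6}$$
Unless $K_1$ faces $K_2$ and $\varepsilon_1$ is on its open side, all traces are close to traces of $v_0$. Then (6) is impossible, since $b_j\ne b_{j'}$ and $v_0$ has no synchronization.

In the remaining case, take solutions $\mu_n\to0$ of (6) with $x(\mu_n)\to\bar x$ modulo 1. Each trace tends to a point of $U(\bar x)$, so an equation of (G2) holds at $\bar x$. By (G2), it is the only one, its root is simple, and no $a_i+\bar x$ equals any $c_k$. So for small $N$, at every solution of (6):

* no other equation (6) holds;
* there is no upstream degeneracy;
* $du=O(|dx|)+O(1)$, and $dG=\gamma\,dx+O(1)$ with $\gamma$ bounded away from zero.

Hence the surface (6) has conormal $d\varepsilon_1+o(1)$, and $du=O(1)$ along it. In each slice it is therefore transverse to $\varepsilon_2=0$ and to the mixed walls. So synchronizations of $K_2$ and pairs of mixed connections are good vertices, and there are no triple connections. On each component of (6), the lift of $x$ stays near one simple root of the limit equation. So these components are remote.

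A synchronization of $K_1$ can appear only if $K_1$ is a double cycle facing $K_2$. The same argument in reversed time treats it. Thus all points of $N$ are good.

**Mixed walls near the axis.** If the lift of $u$ is bounded on a mixed wall, then so is $y$, and the wall is remote. This covers all mixed walls except those of case 4 with $f$ defined on the whole circle.

For those walls, $F=x-y+O(1)$ on the quadrant where both $\varepsilon_i$ are on their open sides. As $\varepsilon_1\to0$ we have $x\to-\operatorname{sgn}(\varepsilon_1)\infty$. As $\varepsilon_2\to0$ we have $-y\to-\operatorname{sgn}(\varepsilon_2)\infty$.

If the two signs agree, then $|F|\to\infty$ at the axis, and each wall is remote. If they differ, then $F$ increases from $-\infty$ to $+\infty$ on each short segment crossing the quadrant in the direction $(1,1)$. Each wall is then a ray. This proves (c).

Every vertex off the axis lies on a remote upstream wall, on a component of (6) or of its time-reversed version, or on a mixed wall with bounded trace. This proves (b).

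### 5.5. A connection with an end at the saddle-node

Reverse time so that the saddle-node $P$ has the form (2) with $\varepsilon=\varepsilon_1$. For $\varepsilon_1\le0$ its stable separatrices lie on $x=\sqrt{-\varepsilon_1}$.

**(i) From a hyperbolic saddle to $P$.** Let $\varepsilon_2$ be the $x$-coordinate of the arriving separatrix on the section $y=1$. The walls are $\varepsilon_1=0$ and the ray $\varepsilon_2=\sqrt{-\varepsilon_1}$. By Lemma 4 there are no others.

**(ii) From $P$ to $P$.** Define $\varepsilon_2$ in the same way, using the orbit that leaves along $y=0$. By (3), the return map to $y=1$ is $x\mapsto\varepsilon_2+Y(x;\mu)$, where $Y$ and its first derivatives are $o(1)$. So all cycles are hyperbolic.

There is at most one connection, and only for $\varepsilon_1\le0$. It is either a non-neutral loop, on the ray $\varepsilon_2=\sqrt{-\varepsilon_1}$, or comes from the gate. In the second case its equation is $x_n=\sqrt{-\varepsilon_1}$, where $dx_n=d\varepsilon_2+o(1)$. These walls are remote and transverse to $e=(1,0)$. They end at the vertices $\varepsilon_1=x_n=0$, which are good.

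**(iii) From $P$ to a hyperbolic saddle $Q$.** On the exit section of (2), shift the transverse coordinate and call it $x$. Choose the shift so that the stable separatrix of $Q$ is at $x=0$; the centre manifold is then at $x=\varepsilon_2$. Every connection ends at $x=0$. For $\varepsilon_1\le0$ the walls are $\varepsilon_1=0$ and the ray $\varepsilon_2=0$.

Let $\varepsilon_1>0$. The separatrices feeding $P$ cross its entrance section at distinct smooth points $z_i$, and arrive at $x=\varepsilon_2+kz_i$. The unstable separatrices of $Q$ may be among them; denote their points by $z_\pm$. On the corresponding sides of $0$ there is a return map
$$R(x)=\varepsilon_2+k\,(z_\pm\pm D_\pm(|x|)),\qquad \pm x>0.$$
If both return, then $z_-<z_+$. Indeed, the separatrix leaving $Q$ to the right stays to the right of the Jordan curve formed by the connection and the other separatrix. So $R$ is increasing.

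Suppose that $R$ has a nonhyperbolic fixed point, say $\bar x>0$. Then $kD_+'(\bar x)=1$, so $\lambda<1$ and $D_+''<0$. The cycle is therefore double. By (1),
$$\bar x=(\lambda+o(1))\,kD_+(\bar x)=o(k),$$
and $R(0+)=\bar x-kD_+(\bar x)$ is negative and $o(k)$.

Separatrices with $z_i>z_+$ arrive above $\bar x$ and converge to the cycle. The others arrive at negative points, and any further returns are negative. So there is no connection. There is no second double cycle, since $R(0-)$ is not $o(k)$. There is no synchronization, since only one stable separatrix comes from the cycle.

Thus all points of $\Sigma\cap\{\varepsilon_1>0\}$ have weight 1, and they satisfy $\varepsilon_2=O(k)$. By (3) and Lemma 6, they are good, with conormals $d\varepsilon_2+o(1)$. By Lemma 7 this set is a union of rays.

### 5.6. Consecutive connections with one common passage

Suppose that the end of one connection is the beginning of the other, and that they do not form a polycycle with two saddles. Then they form a chain, a loop with an attached connection, or a figure eight. Exactly one saddle $Q$ is both an end and a beginning of connections. Reverse time so that $\lambda(Q)>1$.

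Take a section of the $i$th connection, with the stable separatrix at $0$ and the unstable one at $\varepsilon_i$. An orbit goes from one section to another only by passing $Q$. The passage to section $i$ is $x\mapsto\varepsilon_i\pm D(|x|)$, where $D'$ and $\partial_\mu D$ are $o(1)$.

So all cycles are hyperbolic, and every intersection of an unstable separatrix with section $i$ has differential $d\varepsilon_i+o(1)$. Every connection ends at the zero of one of the two sections. Hence there are at most two connections, and their defining functions are independent. Take $e=(1,1)$.

Connections coming from a gate give remote walls, as in §4.3. Any other connection crosses each section at most once. For a chain this is clear. For a figure eight the connection is a loop, and a loop meets a section at most once. For a loop with an attached connection, such an orbit reaches the monodromic side only if the loop is split towards that side, and then it stays there forever.

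So the remaining walls are $\varepsilon_i=0$, and walls $\varepsilon_j\pm D(|\varepsilon_i|)=0$ with $j\ne i$ and $\varepsilon_i$ of one sign. Off the axis these are disjoint rays.

### 5.7. The heart and the lune

Let the two connections form a polycycle with saddles $Q_1,Q_2$. After time reversal and renumbering, $\lambda_1\lambda_2>1$ and $\lambda_1>1$.

Let $x$ be the coordinate on a section of $Q_1\to Q_2$, and $y$ the coordinate on a section of $Q_2\to Q_1$. The stable separatrices are at $x=0$ and $y=0$. The unstable ones are at $x=\varepsilon_1$ and $y=\varepsilon_2$. After a reflection, the passages are
$$y=\varepsilon_2+D_2(x)\quad(x>0),\qquad x=\varepsilon_1+\sigma D_1(\sigma y)\quad(\sigma y>0).$$
Here $\sigma=-1$ for the *heart* and $\sigma=1$ for the *lune*. Orbits on the other sides escape.

Let $R$ be the return map to the $x$-section. Then $\partial_\mu R=d\varepsilon_1+o(1)$ and $R'=D_1'(|y|)D_2'(x)$. If $|y|=O(D_2(x))$, then
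$$R'=O(x^{\lambda_1\lambda_2-1})=o(1).\tag{7}$$
So where $R'=1$ we must have $\lambda_2<1$ and $D_2(x)=o(|y|)$. At such points
$$xR''/R'=\lambda_2-1+o(1)+O(D_2(x)/|y|)<0.$$
Thus both parts of Lemma 6 apply.

**The heart** (compare [Du]). For $\varepsilon_2\ge0$ no orbit returns, and the only walls are $\varepsilon_1=0$ and $\varepsilon_2=0$.

For $\varepsilon_2<0$ define $x^*$ by $D_2(x^*)=-\varepsilon_2$. The map $R$ is defined on $[0,x^*]$. The endpoints of this interval lie on the stable separatrices, and $R(0)$ and $R(x^*)=\varepsilon_1$ lie on the unstable ones. The image of $R$ has length $D_1(D_2(x^*))=o(x^*)$. The possible degeneracies are:

* $R(0)=0$ or $R(x^*)=x^*$, but not both, since the image is short;
* $R^n(0)=x^*$, which forces $R(x)>x$ everywhere;
* $R^n(x^*)=0$, which forces $R(x)<x$ everywhere;
* a double cycle, which is then the only fixed point of $R$.

These exclude each other. Only one stable separatrix comes from a double cycle. So all these points have weight 1.

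By (1), $\partial x^*/\partial\varepsilon_1=o(1)$. So by Lemma 6 every defining function has nonzero derivative in $\varepsilon_1$. In each case the image of $R$ meets $[0,x^*]$, so $|\varepsilon_1|\le2x^*$. By Lemma 7 all walls are rays.

**The lune.** A connection can end at $x=0$ only if $\varepsilon_1\le0$, and at $y=0$ only if $\varepsilon_2\le0$. The connections starting at $Q_1$ or $Q_2$ therefore give the walls
$$\varepsilon_1=0,\qquad\varepsilon_2=0,\qquad\varepsilon_1+D_1(\varepsilon_2)=0\ \ (\varepsilon_2>0),\qquad\varepsilon_2+D_2(\varepsilon_1)=0\ \ (\varepsilon_1>0).$$
Off the axis these are disjoint rays.

The other connections come from the gate, and their walls are remote. By Lemma 6, at an intersection of such a separatrix with the $x$-section, $dx$ is a positive multiple of $d\varepsilon_1+o(1)$. At the next intersection $dy=d\varepsilon_2+o(1)+D_2'\,dx$. So these walls are transverse to $e=(1,1)$.

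By (7), double cycles occur only for $\varepsilon_2>0$, and they satisfy $D_2(x)\le\varepsilon_2$. At a double cycle $\varepsilon_1<R(0)<0$. As in §5.3, there is then no connection and no synchronization, these points are good, and they form rays by Lemma 7.

It remains to show that two simultaneous connections are independent. They require $\varepsilon_1,\varepsilon_2\le0$. The one ending at $x=0$ has conormal $d\varepsilon_1+o(1)$, which settles the case $\varepsilon_2=0$. Let $\varepsilon_2<0$.

Let $p$ be the last positive value of $y$ on the connection ending at $x=0$; put $p=0$ if $\varepsilon_1=0$. Let $q$ be the last positive value of $y$ on the other connection. Then
$$\varepsilon_1+D_1(p)=0,\qquad \varepsilon_2+D_2(x^*)=0,\qquad\text{where }x^*=\varepsilon_1+D_1(q)>0.$$
In particular $q>p$.

We first show that $x^*\asymp D_1(q)$. Since $\varepsilon_1,\varepsilon_2\le0$, the return map to the $y$-section has derivative at least $\lambda_1\lambda_2-o(1)>1$ in the coordinate $\log y$. In the first fundamental interval, the finitely many separatrices from the gate are a definite distance apart in this coordinate. So all their later intersections are too. Thus $p/q$ is bounded away from 1, and
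$$x^*=D_1(q)-D_1(p)\asymp D_1(q).\tag{8}$$

Next let $y,y'$ be consecutive positive values on either connection, and let $x=\varepsilon_1+D_1(y)$ be the point between them. Then $D_2(x)\ge y'\ge p$, while $D_2(|\varepsilon_1|)=D_2(D_1(p))=o(p)$. So $\varepsilon_1=o(x)$ and $x\asymp D_1(y)$. Consequently
$$D_2'(x)\,y^{\lambda_1-1}=O(y^{\lambda_1\lambda_2-1})=o(1).\tag{9}$$
By (8), this also holds for the pair $(x,y)=(x^*,q)$.

Let a dot denote the derivative along the wall of the first connection, within the slice, normalized by $\dot\varepsilon_2=1$. Put $M=1+\max|\dot y|$, where the maximum is over all positive values of $y$ on both connections. By (1), the derivative of $D_1(y)$ is $O(My^{\lambda_1-1})$. In particular $\dot\varepsilon_1=O(Mp^{\lambda_1-1})$. Since $p\le y$, we get $\dot x=O(My^{\lambda_1-1})$. Now (9) gives
$$\dot y'=1+o(M).$$
The first values of $y$ have bounded derivatives, so $M=O(1)$. The same computation at $(x^*,q)$ shows that the defining function $\varepsilon_2+D_2(x^*)$ of the second connection has derivative $1+o(1)\ne0$. So the two connections are independent.

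### 5.8. The remaining pairs

Now there is no double cycle, and neither degeneracy lies behind a gate of the other. No connection has an end at a saddle-node, and no connection ends where the other begins.

By Lemma 4, the only non-idle separatrices are the connections and those crossing the gates of attracting loops. An orbit that passes along one connection and leaves its neighbourhood either escapes, or crosses an exit gate into a disc without degeneracies.

So the argument of §4.2 applies to $K_1$ and $K_2$ separately. It gives two systems of disjoint walls, with conormals $d\varepsilon_1+o(1)$ and $d\varepsilon_2+o(1)$. All of them except $\varepsilon_i=0$ are remote. Take $e=(1,1)$.

This exhausts the cases and proves Proposition 3. ∎

## 6. Proof of the theorem

We use three known results.

**Sierpiński's theorem.** A continuum is not a union of countably many, and at least two, disjoint nonempty closed sets.

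**Isotopy extension [OT].** Every isotopy of a continuum in the plane, starting at the identity, extends to an isotopy of the plane starting at the identity.

**Classification of phase portraits** (Andronov–Leontovich–Gordon–Maier [ALGM], in Fedorov's formulation; see [GI]). Consider a field with finitely many cycles and finitely many singular points, all of finite multiplicity. Choose closed transversals near its attracting and repelling points, on both sides of its cycles, and near its monodromic polycycles. Form the labelled graph consisting of these transversals, the singular points, the cycles, and the separatrices cut off at the transversals. If the graphs of two fields are isotopic on $S^2$, then the fields are orbitally topologically equivalent, with the induced correspondence of singular points and separatrices.

**Lemma 8.** *Along a path of admissible fields on which the degeneracies persist and no new ones appear, all fields are orbitally topologically equivalent. The equivalence takes saddles and separatrices to their continuations along the path.*

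*Proof.* The statement is local along the path. Singular points, cycles and connections vary continuously and keep their types.

No cycle is born from a singular point or a cycle, since their orders of degeneracy are constant. None is born from a polycycle either. Indeed, the polycycle stays intact, and by (1), (3) and (G1) its return map, if it has one, has no fixed points in a uniform neighbourhood.

So the closed transversals persist. Every separatrix that is not a connection crosses one of them or enters the interior of a nodal sector. Both conditions are open along the path. Hence the graph moves by an isotopy. ∎

**Proposition 9.** *Let $V_t$ be a smooth deformation of a good family $V_0$. On a small interval $T=[0,t_0]$ all $V_t$ are good, and there is an isotopy $h_t$ of $B$, with $h_0=\mathrm{id}$, such that every path $t\mapsto(h_t(\varepsilon),t)$ satisfies the assumptions of Lemma 8.*

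*Proof.* By Proposition 3 and compactness, all points of $B\times T$ are good when $t_0$ is small. Then $Z$ is compact. The set $\Sigma\setminus Z$ is a union of smooth surfaces, which we call *leaves*. They are transverse to the slices, and their tangent planes are continuous on $\Sigma\setminus Z$.

**Step 1: motion of the vertices.** Each point of $Z_t$ is an isolated solution of one of the countably many systems in the proof of Proposition 2. So $Z_t$ is countable.

By the implicit function theorem, each vertex lies on a unique maximal *vertex arc*: a graph over an interval of $t$ along which its degeneracies persist. At an end $t^*$ of this interval, the limit set of the arc is a continuum in $Z_{t^*}$, hence a point $O$. By (b), the arc is the axis at $O$, so it continues. Thus $Z$ is a countable disjoint union of vertex arcs defined on all of $T$.

Sierpiński's theorem now gives the following fact.

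(∗) *If graphs of continuous maps $T\to B$ have a Hausdorff limit contained in $Z$, then they converge uniformly to one vertex arc.*

In particular, vertex arcs depend continuously on their points.

**Step 2: a triangulation.** We claim that the components of $\Sigma_0$ missing $\partial B$ have diameters bounded below. Cover $\Sigma_0$ by finitely many neighbourhoods from Proposition 3. A very small component lies in one of them. It cannot contain the point of the axis, since that point lies on a fixed arc of $\Sigma_0$. By (a), or by the weight 1 case, each of its points is then interior to an arc transverse to a fixed vector $e$. A linear function with kernel $\mathbb Re$ has no maximum on this compact component, which is absurd.

Choose a smooth triangulation of $B$, with mesh below that bound, in general position. This means that its corners miss $\Sigma_0$, and its edges miss the countable set $Z_0$ and are transverse to the countably many curves of $\Sigma_0$. Let $\Gamma$ be its 1-skeleton. After decreasing $t_0$, general position holds for all $t\in T$.

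For each triangle $\Delta$, every component of $\Sigma_0\cap\Delta$ meets $\partial\Delta$. So
$$Y_\Delta=\partial\Delta\cup(\Sigma_0\cap\Delta)$$
is a continuum.

**Step 3: a vector field on the leaves.** Cover the vertex arcs by the axes of countably many neighbourhoods from Proposition 3. Consider all their rays $\psi$, and all closed intervals $J'$ from a countable neighbourhood basis of $T$.

Whenever $\psi((0,s_0]\times J')$ contains no vertices for some $s_0$, choose a sequence of *barriers* $\psi(\{s_k\}\times J')$ with $s_k\to0$. There are countably many curves to choose, and we choose them one at a time. Take the $m$th so close to its axis that it misses $\Gamma\times T$ and the previous curves, and lies within $1/m$ of $Z$. The barriers are then disjoint and locally finite in $\Sigma\setminus Z$.

Near a point of $\Sigma\setminus Z$ choose coordinates $(u,w,t)$ in which the leaves are graphs over $(w,t)$. If a barrier or $\Gamma\times T$ passes through the point, choose $w$ constant on it. Take the vector field tangent to the leaves with $\dot t=1$ and $\dot w=0$.

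A partition of unity combines these fields into a continuous field $X$ on $\Sigma\setminus Z$ with $Xt=1$. It is smooth along the leaves, and tangent to the leaves, to the barriers and to $\Gamma\times T$. A path in $\Sigma\setminus Z$ stays in one leaf. So trajectories of $X$ are unique, and therefore depend continuously on their initial points.

**Step 4: trajectories are defined on all of $T$.** Suppose a trajectory cannot be continued to a time $t^*$. Its limit set is a continuum in $Z_{t^*}$, hence a vertex $O$. By (c), the trajectory eventually has the form $\psi(s(t),t)$ on a ray, with $s(t)\to0$.

Suppose that some rectangle $\psi((0,s_0]\times J')$, with $J'$ a neighbourhood of $t^*$ in $T$, contains no vertices. Then the trajectory must cross a barrier, which contradicts uniqueness.

Otherwise, vertices on the ray accumulate at $O$. By (∗), their vertex arcs converge uniformly to the axis, and they are disjoint from it. The degeneracy of the ray persists along these arcs. So all but finitely many of them stay on the ray over a fixed neighbourhood of $t^*$. The trajectory must cross one of them, although it contains no vertices. This is again a contradiction.

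**Step 5: the isotopy.** Trajectories and vertex arcs define bijections $h_t:\Sigma_0\to\Sigma_t$. We already know that they are continuous, jointly with $t$, off $Z_0$.

Let $p_n\to p\in Z_0$, and take a Hausdorff limit of the paths through $p_n$. Suppose it contains a point outside $Z$. Then continuous dependence makes it the trajectory through that point. This trajectory misses $Z$, whereas the limit contains $p$. So the limit lies in $Z$, and by (∗) it is the vertex arc of $p$. Thus $h_t$ is an isotopy of the compact set $\Sigma_0$.

On each edge of $\Gamma$, this isotopy moves the points of $\Sigma_0$ along the edge and preserves their order. Extend it affinely on the complementary intervals, fixing the corners. We obtain an isotopy of each continuum $Y_\Delta$.

Regard $\Delta$ as a plane triangle, and extend this isotopy to the plane by [OT]. The extension preserves $\partial\Delta$, and hence $\Delta$. The extensions agree on $\Gamma$, so they define an isotopy $h_t$ of $B$ with $h_t(\Sigma_0)=\Sigma_t$.

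Every path $(h_t(\varepsilon),t)$ is now a vertex arc, lies in a leaf, or consists of Morse–Smale fields. So Lemma 8 applies to it. ∎

**End of the proof.** Density is Proposition 2.

Let $V$ be good and let $W_n\to V$. After passing to a rapidly converging subsequence, there is a smooth deformation with $V_0=V$ and $V_{1/n}=W_n$. Namely, take
$$V_t=V+\sum_n\chi_n(t)(W_n-V),$$
where the $\chi_n$ are bump functions with disjoint supports and $\chi_n(1/n)=1$.

By Proposition 9 and Lemma 8, for large $n$ the family $W_n$ is good and weakly equivalent to $V$ through $h_{1/n}$. These maps tend uniformly to the identity. The equivalence takes each hyperbolic saddle, with its separatrices, to its continuation along the path $(h_t(\varepsilon),t)$. This continuation depends continuously on the path, which gives Sep-tracing.

So every sequence converging to $V$ has a subsequence satisfying all conclusions of the theorem. Since the space of families is metrizable, these conclusions hold on a neighbourhood of $V$. ∎
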